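\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\newcommand{\eps}{\varepsilon}

\title{Smith's conjecture on longest cycles holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smith conjectured in 1984 that two longest cycles in a $k$-connected graph always have at least $k$ common vertices. We prove that they have at least $(1-o(1))k$, which is asymptotically optimal and improves the recent bound $k/600$ of Ma, Ning and Zhao. The same holds for two longest paths, and for a longest path and a longest cycle, which confirms conjectures of Hippchen and Zhan asymptotically. The main tool is a lemma stating that a weighted path whose ends are joined by many internally disjoint paths has almost all of its weight on a single cycle. Its proof combines minimum-cost flows, a procedure for merging cycles, and an induction on the proportion of weight lost.
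\end{abstract}

\maketitle

\section{Introduction}

Two longest cycles in a $2$-connected graph have at least two vertices in common, and it is natural to expect that higher connectivity forces a larger intersection. The following conjecture, recorded by Gr\"otschel~\cite{Gr} in 1984, makes this precise.

\begin{conj}[Smith]\label{conj}
For $k\ge2$, any two longest cycles in a $k$-connected graph share at least $k$ vertices.
\end{conj}

The graph $K_{k,2k}$ shows that $k$ would be best possible. The conjecture is known for $k\le8$~\cite{Gr,ST}, and for $n$-vertex graphs with $k\ge(n+30)/9$~\cite{Gu}. For general graphs, Chen, Faudree and Gould~\cite{CFG} proved a lower bound of order $k^{3/5}$ in 1998. The exponent was raised to $5/8$ by Groenland, Longbrake, Steiner, Turcotte and Yepremyan~\cite{GLSTY}, to $2/3$ by Ma and Zhao~\cite{MZ1}, and to $8/11$ by D.~Chen~\cite{Ch}. Very recently, Ma, Ning and Zhao~\cite{MNZ} obtained the first linear bound, $k/600$. Our first main result is that Conjecture~\ref{conj} is asymptotically true.

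\begin{thm}\label{thm:cycles}
For every $\eps>0$ there is $k_0$ such that, for all $k\ge k_0$, any two longest cycles in a $k$-connected graph share at least $(1-\eps)k$ vertices.
\end{thm}

Hippchen~\cite{Hi} conjectured that two longest paths in a $k$-connected graph share at least $k$ vertices, and Zhan~\cite{Zh} conjectured the same for a longest path and a longest cycle. Our second main result gives the asymptotic form of both statements.

\begin{thm}\label{thm:paths}
For every $\eps>0$ there is $k_0$ such that, for all $k\ge k_0$, a longest path in a $k$-connected graph shares at least $(1-\eps)k$ vertices with every longest path and with every longest cycle.
\end{thm}

Both theorems come from the following key lemma, which says that a path avoiding a longest cycle is short. We write $|H|$ for the number of vertices of $H$.

\begin{lem}\label{lem:key}
For every $\eps>0$ and all sufficiently large $k$, the following holds. Let $C$ be a longest cycle in a $k$-connected graph $G$, and let $B$ be a path in $G-C$. If some set of at most $2k^2$ vertices meets all paths from $B$ to $C$, then
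\[ |C|\ge(1-\eps)\,k\,(|B|+1). \]
\end{lem}

To prove it, we insert long pieces of $B$ between consecutive attachments on $C$. This strategy is also used in~\cite{MNZ}. There the pieces come from a rooted version of a theorem of Bondy and Locke~\cite{BL}: if the ends of a path are joined by three internally disjoint paths, then some cycle contains a sixth of its edges. In a related direction, Locke~\cite{Lo} showed that a $k$-connected graph with a path of length $\ell$ has a cycle of length at least $\frac{2k-4}{3k-4}\ell$. We cannot afford to lose a constant factor, and most of the paper is devoted to the following statement.

\begin{lem}\label{lem:close}
For every $\eps>0$ there is $N$ with the following property. Let $P$ be a path in a multigraph, with non-negative weights $w$ on its edges. If the ends of $P$ are joined by $N$ internally disjoint paths, then some cycle contains edges of $P$ of total weight at least $(1-\eps)w(P)$.
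\end{lem}

It is essential that $N$ does not depend on the length of $P$. We deduce the theorems in Section~\ref{sec:thms}, prove Lemma~\ref{lem:close} in Sections~\ref{sec:few} and~\ref{sec:close}, and prove Lemma~\ref{lem:key} in Section~\ref{sec:key}. The only outside results used are standard facts on disjoint paths, matchings and flows, for which we refer to~\cite{Sch}.

\section{Proof of Theorem~\ref{thm:cycles} and Theorem~\ref{thm:paths}}\label{sec:thms}

The separator required by Lemma~\ref{lem:key} is provided by a well-known exchange argument; see DeVos~\cite{DV} and~\cite{GLSTY}.

\begin{proof}[Proof of Theorems~\ref{thm:cycles} and~\ref{thm:paths}]
Let $C$ be a longest cycle of a $k$-connected graph $G$, and let $D$ be a longest cycle or a longest path. Then $|D|\ge|C|>k$. Put $m=|V(C)\cap V(D)|$. We may assume $m<k$.

Suppose that two disjoint paths, with no inner vertex on $C\cup D$, join the same component of $C-D$ to the same component of $D-C$. Their ends bound a subpath of each component. Exchanging these subpaths by means of the two paths turns $C$ into a cycle and $D$ into a cycle or path, respectively, and increases the total length. This is impossible. In particular $m\ge1$, and there are at most $m+m(m+1)\le2k^2$ disjoint paths from $D-C$ to $C$.

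Let $B$ be a largest component of $D-C$. It is a path, and by Menger's theorem Lemma~\ref{lem:key} applies to it. As $D-C$ has at most $m+1$ components, $|B|+1>|C|/(m+1)$. The lemma, used with $\eps/2$, gives $m+1\ge(1-\eps/2)k$. Hence $m\ge(1-\eps)k$ for large $k$.

For two longest paths, add a vertex adjacent to all of $G$. The new graph is $(k+1)$-connected and the two paths extend to longest cycles of it, so the result for cycles applies.
\end{proof}

\section{Reduction to boundedly many cycles}\label{sec:few}

In this section and the next, graphs may have parallel edges, two parallel edges form a cycle, and all weights are non-negative. We first prove a version of Lemma~\ref{lem:close} that allows a bounded number of cycles. For the induction we need to treat several paths at once.

A \emph{$(q,c)$-instance} consists of
\begin{itemize}
\item a union $F$ of at most $q$ disjoint non-trivial paths, with edge weights $w$;
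\item a set $U$ of distinct vertices $u_1,v_1,\dots,u_h,v_h$ outside $F$, where $h\le q$;
\item for each $i$, a family of $c$ paths from $u_i$ to $v_i$, called \emph{tracks}.
\end{itemize}
We require that all $hc$ tracks are internally disjoint, that their inner vertices are vertices of degree two in $F$, and that their edges, called \emph{chords}, are not edges of $F$. Let $G$ be the union of $F$ and the tracks. A \emph{solution} is a subgraph of $G$ of maximum degree at most two whose vertices of degree one are exactly the ends of the paths of $F$ and the vertices of $U$. We ignore its isolated vertices. Its \emph{loss} is the weight of the edges of $F$ that it omits.

\begin{prop}\label{prop:few}
For all $\beta>0$ and $q\ge1$ there are $\theta>0$ and $c_0$ such that every $(q,c)$-instance with $c\ge c_0$ has a solution of loss at most $\beta w(F)$ with at most $1/\theta$ cycles, each of which meets at least $\theta c$ tracks.
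\end{prop}

A solution of small loss is easy to find, but it may have many cycles. We shall merge those that meet many tracks. If the others carry much weight, we show instead that this weight can be kept entirely, which improves any previously known value of $\beta$.

A \emph{$K$-flow} is a family of internally disjoint paths in $G$, each from some $u_i$ to some $v_j$ and with no inner vertex in $U$, such that every vertex of $U$ is an end of exactly $K$ of them. The tracks provide a $K$-flow whenever $K\le c$.

\begin{lem}\label{lem:switch}
If $\Phi$ is a $K$-flow and $K>q$, then there is a solution of loss at most $2w(F)/(K-q)$ all of whose chords belong to $\Phi$.
\end{lem}

\begin{proof}
Orient each path of $F$ and close it to a directed cycle with a new arc. Form a bipartite graph with an out-copy and an in-copy of each vertex of $F$, an out-copy of each $u_i$ and an in-copy of each $v_i$. Represent the arcs of the directed cycles by red edges and the arcs of $\Phi$ by blue edges. Join the two copies of each vertex not on $\Phi$ by a blue edge, representing a loop.

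Every copy of a vertex of $F$ has one edge of each colour. So there are $hK$ internally disjoint alternating paths from the $u_i$ to the $v_j$. By K\H{o}nig's edge-colouring theorem they split into $K$ groups, each having exactly one path at each vertex of $U$. At least $K-q$ groups contain no new arc. For such a group, take its blue edges and all red edges not in it. These cover every copy once, so they represent disjoint directed paths and cycles. Deleting the new arcs, the loops, and the $2$-cycles that traverse a single edge in both directions leaves a solution. An edge of $F$ is omitted only if one of the at most two edges representing it lies in the group. Now average over the groups.
\end{proof}

A \emph{layout} of a graph is a map $\pi$ from its vertices to $\mathbb Z$, and $\pi^{-1}(\ell)$ is \emph{level} $\ell$. The \emph{span} of a subgraph is the smallest interval of integers containing the levels of its vertices. An edge $yz$ \emph{crosses} $\ell$ if $\pi(y)\le\ell<\pi(z)$, and is \emph{long} if $|\pi(y)-\pi(z)|\ge2$.

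\begin{lem}\label{lem:layout}
Let $\Phi$ be a $K$-flow with as few chords as possible. Then $G-U$ has a layout in which every chord of $\Phi-U$ joins different levels, and every $\ell$ is crossed by at most $9qK$ edges that are long or lie in $F\cup\Phi$.
\end{lem}

\begin{proof}
Replace each vertex $z$ of $F$ by an arc $z^-z^+$ of capacity one and cost zero. Replace each edge $yz$ by arcs $y^+z^-$ and $z^+y^-$ of infinite capacity, with cost one for chords and zero otherwise. Edges at $u_i$ are directed outwards and edges at $v_i$ inwards. Then $\Phi$ is a minimum-cost flow, so its residual network has an integer potential $p$. That is,
\[ p(z^-)\le p(y^+)+\operatorname{cost}(yz), \]
with equality if $\Phi$ passes from $y$ to $z$. Moreover $p(z^+)\ge p(z^-)$ for $z$ on $\Phi$, and $p(z^+)\le p(z^-)$ otherwise.

Put $\pi(z)=p(z^-)$, and call $z$ a hub at $\ell$ if $p(z^-)\le\ell<p(z^+)$. Along each path of $\Phi-U$ the potential does not decrease, and it increases on chords. So there are at most $qK$ hubs at $\ell$, and at most $qK$ edges of $\Phi$ cross $\ell$. If a long edge or an edge of $F$ crosses $\ell$, then its lower end is a hub at $\ell$ or $\ell-1$. The bound follows, as $G-U$ has maximum degree at most four.
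\end{proof}

We merge two cycles by means of two connecting paths whose ends are close together. This is a standard operation. Other schemes that merge cycles repeatedly appear in the work of Segal and Verstra\"ete~\cite{SV} and of Ma and Zhao~\cite{MZ2}.

\begin{obs}\label{obs:merge}
For all $d$ and $\eta>0$ there is $R_0$ with the following property. Let $Z,Z'$ be disjoint cycles, and let $Y$ be a union of at most $d$ disjoint subpaths of them, with at most $d$ weight functions on its vertices and edges. Suppose there are $R_0$ disjoint $Z$--$Z'$ paths with ends in $Y$. Then $Z$ and $Z'$ can be merged into one cycle by adding two of these paths and deleting only vertices and edges of $Y$, which carry at most a $2\eta$-fraction of each weight function.
\end{obs}

\begin{proof}
Label each end by its subpath and, for each non-zero weight function, by the fraction of that weight preceding it on the subpath, rounded down to a multiple of $\eta$. If $R_0$ is large, two paths receive the same labels on both cycles. Add them, and delete the edges and inner vertices of the two subpaths between their ends.
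\end{proof}

The difficulty is to perform arbitrarily many merges without the losses accumulating. A layout makes this possible.

\begin{lem}\label{lem:merge}
For all $\Delta,\theta,\eps>0$ there are $p$ and $c_0$ such that the following holds for $c\ge c_0$. Consider a graph with a layout, a family of at most $\Delta c$ disjoint paths called tracks, and a family $\mathcal Z$ of disjoint cycles with edge weights $w$ and at most $\Delta$ special edges. Suppose that for every $\ell$:
\begin{enumerate}
\item[(i)] $\ell$ lies in the span of at most $\Delta$ cycles of $\mathcal Z$;
\item[(ii)] $\ell$ is crossed by at most $\Delta$ edges of $\mathcal Z$ and at most $\Delta$ long edges of tracks;
\item[(iii)] if $\ell$ is even, the vertices of level $\ell$ not on $\mathcal Z$ can be partitioned into at most $\Delta$ paths.
\end{enumerate}
Call a cycle \emph{$\theta$-rich} if it has a special edge or meets at least $\theta c$ tracks. Then there are at most $p$ disjoint $(\theta/2)$-rich cycles that contain all special edges, and all but $\eps w(\mathcal Z)$ of the weight on the $\theta$-rich cycles of $\mathcal Z$.
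\end{lem}

\begin{proof}
\emph{Step 1: adding cycles.} A \emph{passage} is a subpath of a track from level $4j$ to level $4j+2$ with non-empty interior contained in level $4j+1$. It is \emph{free} if it avoids $\mathcal Z$. For each $j$ we add boundedly many cycles of weight zero to $\mathcal Z$, so that only boundedly many passages stay free.

Treat the paths $A$ given by (iii) in level $4j$ one at a time, while maintaining a partition as in (iii) of level $4j+2$. Let $y$ be the first vertex of $A$ at which a free passage starts, and let this passage end on the path $A'$ of the partition. Let $y'$ be the last vertex of $A$ with a free passage to $A'$. If $y=y'$, disregard from now on the at most two passages from $y$ to $A'$. Otherwise add the cycle formed by the two passages, $A[y,y']$ and a subpath of $A'$. Repeat while possible. After a step, no passage still under consideration joins $A$ to $A'$ or starts on $A$ before $y'$, and $A'$ has split into at most two paths. Thus each $A$ at most doubles the size of the partition, and there are at most $\Delta2^\Delta$ steps for each $j$.

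Now replace $\pi$ by $\lfloor\pi/4\rfloor$. After enlarging $\Delta$, conditions (i) and (ii) still hold, and so does the following.
\begin{itemize}
\item[$(*)$] For each $\ell$ there is a set $E_\ell$ of at most $\Delta$ edges such that every subpath of a track from a level below $\ell$ to a level above $\ell$ contains an edge of $E_\ell$ or a vertex of $\mathcal Z$ in level $\ell$.
\end{itemize}
Indeed, let $E_\ell$ consist of the long track edges that crossed $4\ell$ or $4\ell+1$, and one edge of each free passage. Put $p=\Delta+2\Delta/\theta$. Take $R$ large in terms of $\Delta,\theta,\eps$, and then $c_0$ large.

\emph{Step 2: planning the merges.} We group the cycles into classes. Initially every cycle forms its own class and all classes are \emph{active}. Along the way some classes are retired and some tracks are discarded. A \emph{connector} is a subpath of an undiscarded track with ends in different active classes and no inner vertex in an active class.

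Take an active class $X$ for which the right end $r$ of its span is smallest. These values $r$ never decrease, so no retired class meets level $r+1$. By $(*)$, all but at most $\Delta$ connectors leaving $X$ stay in levels at most $r+1$. They end in classes whose spans contain $r$ or $r+1$. We only ever unite $X$ with such a class, so the span of a class is the union of the spans of its cycles. By (i) there are therefore at most $2\Delta$ such classes.
\begin{itemize}
\item Suppose $2R$ of these connectors lead to the same class $X'$. Among $2R$ of them, \emph{select} the $R$ whose lowest levels are highest. Let $\ell_0$ be the lowest level that the selected ones meet. Unite $X$ and $X'$, and call this a merge with \emph{window} $[\ell_0,r+1]$.
\item Otherwise at most $5\Delta R$ connectors leave $X$, and we retire $X$. If $X$ contains a $\theta$-rich cycle, we call it \emph{final} and discard all tracks meeting it.
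\end{itemize}
Continue until no class is active.

There are at most $p$ final classes. Each one discards at most $5\Delta R$ tracks that meet other active classes. So among the first $\lfloor p\rfloor+1$ final classes, each without a special edge would discard at least $\theta c-5\Delta Rp\ge\theta c/2$ new tracks. This can happen at most $2\Delta/\theta$ times.

\emph{Step 3: the windows have bounded overlap.} From now on we consider only merges within final classes. Their connectors are distinct subpaths of tracks between consecutive vertices of final classes, so they are internally disjoint. We claim that each $\ell$ lies in at most $9\Delta^2$ of their windows.

At most $3\Delta$ merges unite two classes whose spans both meet $[\ell-1,\ell+1]$, since each of them reduces the number of such classes. In any other merge whose window contains $\ell$, one of the two classes lies above level $\ell+1$. Its $R$ unselected connectors therefore run from above $\ell+1$ to below $\ell+1$. By $(*)$, each contains an edge of $E_{\ell+1}$ or passes through one of at most $\Delta$ retired classes. In the second case it contains one of the at most $5\Delta R$ connectors that left this class when it was retired. So there are at most $(\Delta+5\Delta^2R)/R\le6\Delta^2$ such merges, proving the claim.

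\emph{Step 4: merging.} Scale $w$ to have total weight one, unless it is zero. Add weight one to each special edge. In each final class with no special edge, choose $\lceil\theta c\rceil$ vertices of a $\theta$-rich cycle on distinct tracks, and spread a further unit of weight evenly over the edges following them on that cycle. The resulting weight $w'$ has total at most $1+\Delta+p$. Choose $\eta$ with $36\Delta^2\eta(1+\Delta+p)\le\min\{\eps,1/2\}$.

Perform the merges in the planned order, keeping one cycle for each class. Consider a merge with window $W$. From its two cycles, remove the edges of $\mathcal Z$ with exactly one end in $W$. Also remove the edges and inner vertices of previously inserted connectors that meet both $W$ and its complement. By (ii) and Step~3, the part left within $W$ is a union $Y$ of $O(\Delta^2)$ paths; here we remove one edge from a cycle that is still intact. Every later window that meets $W$ contains the right end of $W$, so there are at most $9\Delta^2$ such windows. For each of them, weight the vertices of $Y$ by the number of its selected connectors ending there. Apply Observation~\ref{obs:merge} with these weights and $w'$.

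By Step~3, throughout the process each weight function loses at most an $18\Delta^2\eta$-fraction of its total. Hence, when a merge is due, at least $R/2$ of its selected connectors still have both ends on the current cycles. At least $R/6$ of these are disjoint, so the observation does apply. The total loss of $w'$ is at most $\min\{\eps,1/2\}$, and so the cycles obtained for the final classes are as required.
\end{proof}

The last ingredient will be used to cut an instance into smaller ones.

\begin{lem}\label{lem:seq}
For all $s$ and $\delta>0$ there is $\gamma>0$ with the following property. Let $\sigma_1,\dots,\sigma_c$ be sequences indexed by $0,\dots,m$ that take at most $s$ different values at each position, and all agree at $0$ and at $m$. Let $\omega_1,\dots,\omega_m\ge0$. Define the cost of $(i,j)$ to be zero if $j=i+1$, and $\omega_{i+1}+\dots+\omega_j$ if $j>i+1$. Then there are positions $0=j_0<\dots<j_a=m$ and values $\alpha_0,\dots,\alpha_a$ such that
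\begin{itemize}
\item for each $b$, at least $\gamma c$ indices $t$ satisfy $\sigma_t(j_{b-1})=\alpha_{b-1}$ and $\sigma_t(j_b)=\alpha_b$;
\item the pairs $(j_{b-1},j_b)$ have total cost at most $\delta\sum_j\omega_j$.
\end{itemize}
\end{lem}

\begin{proof}
Put $H=\lceil2s/\delta\rceil$, $\gamma=1/(2Hs^2)$ and $M=s^2\gamma c$. Let $f(j,\alpha)\in[0,\infty]$ be the least cost of a chain of steps as in the first condition from position $0$ to value $\alpha$ at position $j$. For $i<j$, all but at most $M$ indices $t$ satisfy $f(j,\sigma_t(j))\le f(i,\sigma_t(i))+\operatorname{cost}(i,j)$. For $0\le g\le H$, let $V_g(j)$ be the least $x$ such that $f(j,\sigma_t(j))>x$ for at most $gM$ indices $t$. Then, for $g\ge1$,
\[ V_g(j)\le V_{g-1}(i)+\operatorname{cost}(i,j). \]
Also $V_g(0)=0$, and $V_g(m)$ is the cost we wish to bound.

Call $j$ split for $g$ if $V_{g-1}(j)>V_g(j)$. Each position is split for at most $s$ values of $g$, and $0$ and $m$ never are. Summing the displayed inequality over consecutive non-split positions bounds $V_g(m)$ by the sum of those $\omega_j$ for which $j-1$ or $j$ is split for $g$. Averaged over $g=1,\dots,H$, this is at most $(2s/H)\sum_j\omega_j$.
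\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
For $\beta=1$, delete all cycles from a solution given by Lemma~\ref{lem:switch}. We assume that the proposition holds for some $\beta\in(0,1]$ and all $q$, and prove it for $\beta-\beta^2/8$ and all $q$. Iterating this step proves the proposition.

Fix $q$ and put
\[ K=q+\lceil16/\beta\rceil,\qquad\Delta=100qK,\qquad\delta=\beta^2/32,\qquad T=\lceil1/\delta\rceil. \]
``Bounded'' will mean bounded in terms of $q$ and $\beta$. The constant $\theta>0$ is chosen in Case~2 and depends only on $q$ and $\beta$, and $c$ is large. If a track is a single edge, we put it in the solution and remove its pair from the instance. So assume there is no such track.

To apply Lemma~\ref{lem:merge} to a solution, we close each of its at most $2q$ paths with a new special edge, place $U$ in any level, and use the interiors of the tracks. Deleting the special edges afterwards gives a solution again. It therefore suffices to find a solution of loss at most $(\beta-\beta^2/8-\delta)w(F)$, counting also the weight on cycles that are not $\theta_*$-rich, together with a layout satisfying (i)--(iii) for a bounded parameter. Here $\theta_*>0$ may depend on $q$ and $\beta$.

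Take $\Phi$ and $\pi$ from Lemma~\ref{lem:layout}. A \emph{break} is a vertex of $F$ that is an end of a path of $F$, of a chord of $\Phi$, or of an edge of $F$ joining different levels. Each level has at most $22qK$ breaks. The breaks divide $F$ into edge-disjoint subpaths, called \emph{arcs}. Every arc is a single edge or lies in one level, and each level meets at most $\Delta$ arcs. An arc is \emph{thin} if it meets fewer than $\theta c$ tracks.

\emph{Case 1: the thin arcs have total weight at most $\beta w(F)/4$.} The solution from Lemma~\ref{lem:switch} has loss at most $\beta w(F)/8$, and it contains all or none of the edges of each arc. So the weight on cycles that are not $\theta$-rich belongs to thin arcs. Condition (ii) holds by Lemma~\ref{lem:layout}. Condition (i) follows, since every cycle without a special edge contains a chord joining different levels. Condition (iii) holds because unused vertices are breaks or inner vertices of unused arcs. As $3\beta/8\le\beta-\beta^2/8-\delta$, we are done.

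\emph{Case 2: the thin arcs have total weight more than $\beta w(F)/4$.} Choose a residue class modulo $T$ such that the edges of $F$ lying inside its levels have weight at most $\delta w(F)$. Let $\ell_0<\dots<\ell_m$ be consecutive members of this class with all of $F$ strictly between levels $\ell_0$ and $\ell_m$. The \emph{nodes} of level $\ell_j$ are the at most $\Delta$ paths that $F$ induces on it.

For $1\le t\le c$, let $Q_t$ be the union of the $t$-th tracks of all pairs. Let $\sigma_t(j)$ record
\begin{itemize}
\item for each node of level $\ell_j$, the parity of the number of edges of $Q_t$ from it to higher levels;
\item the set of vertices of $U$ whose neighbour in $Q_t$ has level at most $\ell_j$.
\end{itemize}
Apply Lemma~\ref{lem:seq}, where $\omega_j$ is the weight of the edges of $F$ whose lower end has level in $[\ell_{j-1},\ell_j)$. For two consecutive chosen positions $i<j$, call the set of vertices strictly between levels $\ell_i$ and $\ell_j$ a \emph{zone}. It is \emph{narrow} if $j=i+1$, and \emph{wide} otherwise. The edges of $F$ inside wide zones have weight at most $\delta w(F)$.

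Fix a zone and the at least $\gamma c$ indices $t$ provided for it. Drop the at most $2\Delta$ indices for which $Q_t$ has a long edge crossing $\ell_i$ or $\ell_j-1$. A \emph{strand} of $Q_t$ is a maximal subpath with non-empty interior contained in the zone, or an edge from a node of level $\ell_j$ to $U$ or to another node of that level. Consider the graph on $U$ and the nodes of the two levels in which distinct elements are adjacent if an odd number of strands of $Q_t$ join them. There are boundedly many such graphs, and we keep only the indices giving the most frequent one.

Let $\Gamma$ be the union of these graphs over all zones, keeping parallel edges. The recorded parities agree on both sides of each chosen level, and an even number of edges of $Q_t$ leave any node. Hence every node has even degree in $\Gamma$. The recorded subsets of $U$ increase from $\emptyset$ to $U$, so every vertex of $U$ has degree one in $\Gamma$. For each edge of $\Gamma$, choose one corresponding strand from each $Q_t$ kept for its zone.

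Now treat the nodes one by one. Let a node have degree $2d>0$. Scan it from one end. Whenever the part scanned since the last cut contains a $1/(2d)$-fraction, rounded down, of the strand ends of an edge not yet served, cut this part off as the \emph{port} of that edge, and discard the other strands of the edge. This gives disjoint ports $A_1,\dots,A_{2d}$, in this order. Delete the edges and vertices between $A_{2b-1}$ and $A_{2b}$ for each $b$. Split each port into two subpaths holding half of its strand ends each, up to rounding. Keep only the strands ending in the half next to the deleted part, and call the other half \emph{reserved}. After this, each edge of $\Gamma$ has at least $\gamma'c$ strands and each reserved half meets at least $\gamma'c$ tracks, where $\gamma'>0$ depends only on $q$ and $\beta$. Put $\theta=\gamma'/(8\Delta T)$.

We next define an instance in each zone. Its \emph{pieces} are the arcs meeting the zone if it is narrow, and the paths that $F$ induces on it if it is wide. There are at most $\Delta T$ pieces. From each end of a piece take the shortest subpath meeting $\lceil\theta c\rceil$ tracks, or the whole piece if there is none, and call it a \emph{guard}. The edges of the pieces outside the guards form at most $\Delta T$ disjoint paths; call their union $F'$. For each edge of $\Gamma$ belonging to the zone, at least $c'=\lfloor\gamma'c/2\rfloor$ strands avoid all guards of the zone. Contract the unreserved halves of the ports. Then $F'$, with $c'$ such strands for each edge, is a $(q',c')$-instance for a bounded $q'$. By assumption it has a solution of loss at most $\beta w(F')$.

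Replace each $F'$ by this solution. At each port the solution has exactly one edge, and we keep the part of the port from its reserved end up to that edge. The result is a solution of the original instance. In a narrow zone $F'$ contains no edge of a thin arc, so the total loss is at most
\[ \bigl(\beta(1-\beta/4)+2\delta\bigr)w(F)\le(\beta-\beta^2/8-\delta)w(F). \]

Since $F$ is a forest, each cycle of the new solution is a cycle of one of the smaller solutions, or contains a reserved half, or contains a guard meeting $\lceil\theta c\rceil$ tracks. An original track supplies at most $q'$ tracks of a smaller instance. So all cycles are $\theta_*$-rich for a suitable $\theta_*$.

Finally, use the layout that numbers the chosen levels $0,2,4,\dots$ and the zones between them $1,3,5,\dots$. Each zone contains boundedly many cycles of its smaller solution and boundedly many guards. Each chosen level contains boundedly many nodes and ports. The only chords of the solution that join different new levels are those at ports or at $U$. Together with Lemma~\ref{lem:layout}, this gives (i)--(iii).
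\end{proof}

\section{Proof of Lemma~\ref{lem:close}}\label{sec:close}

Let $P$ have ends $s$ and $t$, and call the given $s$--$t$ paths tracks. Replace each subpath of a track between consecutive vertices of $P$ by a new edge, again called a chord, and delete everything except $P$ and the chords. A cycle in this multigraph gives a cycle of at least the same weight in the original one, unless it consists of an edge of $P$ and a copy of that edge. In that case the edge lies on a cycle formed by two tracks. So it suffices to work in the new multigraph.

We first show that boundedly many edges can always be kept. The argument uses P\'osa rotations~\cite{Po} and is close in spirit to that of H\"aggkvist and Thomassen~\cite{HT}.

\begin{lem}\label{lem:rot}
If there are at least $6q+3$ tracks, then any $q$ marked edges of $P$ lie on a common cycle.
\end{lem}

\begin{proof}
Take a maximal set $A\subseteq V(P)\setminus\{s\}$ containing $t$ with two properties. First, every component of $P[A]$ contains $t$ or an end of a marked edge. Second, for every $u\in A$ there is an $s$--$u$ path $P_u$ that starts with the first edge of $P$ and contains all marked edges and all components of $P-A$. The set $\{t\}$ has both properties.

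Suppose a chord joins $u\in A$ to an inner vertex $x$ of a component $I$ of $P-A$, where $x$ is on no marked edge. Let $x'$ follow $x$ on $P_u$. Then $P_u-xx'+xu$ is a path ending at $x'$. Shorten it one vertex at a time, along $I$, until we reach an end of $I$ or the next edge is marked. All the ends obtained can be added to $A$, a contradiction.

So every chord leaving $A$ leads to an end of a marked edge or of one of the at most $2q+1$ components of $P-A$. There are at most $6q+2$ such vertices. Hence two tracks, followed from $t$, first leave $A$ at the same vertex, which must be $s$. A chord $us$ with $u\in A$ closes $P_u$ to the required cycle.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Take $\theta$ from Proposition~\ref{prop:few} for $q=1$ and $\beta=\eps/2$, and put $p=1/\theta+2$. Let $R$ be large in terms of $p$ and $\eps$, let $b=\lceil R/\eps\rceil$, and let $N$ be large. Partition the inner vertices of $P$ into at most $b+1$ subpaths, called blocks, each of weight at most $w(P)/b$. Keep at least $N/2^{b+1}$ tracks that all meet the same set of blocks.

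Suppose this set has fewer than $R$ blocks. After suppressing the inner vertices of $P$ outside them, at most $R$ edges of $P$ lie outside these blocks. Lemma~\ref{lem:rot} gives a cycle through these edges, and it loses weight at most $Rw(P)/b\le\eps w(P)$.

Otherwise there are $R$ blocks that meet every track. From each end of $P$ take the shortest subpath meeting the interiors of $R$ tracks. Apply Proposition~\ref{prop:few} to $F=P$ and the other tracks, with their ends moved to new copies of $s$ and $t$. The solution contains both subpaths. Identifying the copies with $s$ and $t$ gives at most $p$ disjoint cycles of total weight at least $(1-\eps/2)w(P)$. Each meets the interiors of at least $R$ tracks, and we mark $R$ such vertices on distinct tracks on each cycle.

Suppose that at least two cycles remain and that at most $R/2$ marks have been lost. A set of fewer than $R/2$ vertices misses one of the $R$ blocks and, for each cycle, the interior of some track meeting it. By Menger's theorem, there are $R/2$ disjoint paths from one cycle to the union of the others. At least $R/(2p)$ of them lead to the same cycle. Merge these two cycles by Observation~\ref{obs:merge}, applied to $w$ and the marks with $\eta=\min\{\eps,1\}/(4p^2)$. In at most $p$ such steps we lose at most $R/2$ marks and weight at most $\eps w(P)/2$, and we end with a single cycle.
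\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

We may assume $\eps<1/100$, and it suffices to prove the lemma with $12\eps$ in place of $\eps$. Let $N\ge1/\eps$ be given by Lemma~\ref{lem:close} for $\eps/3$, and put $N_1=4N^2$. Implicit constants depend only on $\eps$.

A \emph{fan} from $v$ to $J$ is a family of paths from $v$ to distinct vertices of $J$ that are disjoint apart from $v$. Two disjoint paths, possibly single vertices, are \emph{linked} if they are joined by $N$ internally disjoint paths after each is contracted. An \emph{end segment} of a path is a subpath containing one of its ends.

\begin{lem}\label{lem:join}
Let $F$ be a union of disjoint paths in a graph $H$, with edge weights $w$ and $w(F)>0$. Let $x$ and $y$ be ends of different paths of $F$. The end segments below are assumed to be disjoint, to avoid $x$ and $y$, and to have weight zero. Then $H$ has an $x$--$y$ path of weight at least $(1-2\eps)w(F)$ in each of the following cases.
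\begin{enumerate}
\item[(a)] $F$ has two paths, and at their other ends there are linked end segments.
\item[(b)] $F$ has three paths, and at their other four ends there are end segments $v,v',J,J'$, where $v$ and $v'$ are single vertices. There are fans of size $N_1$ from $v$ to $J$ and from $v'$ to $J'$. The path containing neither $x$ nor $y$ has one of $v,J$ at one end and one of $v',J'$ at the other.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), contract the two segments and add a new edge $xy$ of weight $w(F)$. Apply Lemma~\ref{lem:close} to the resulting path. We lose at most $\eps w(F)$, so the cycle obtained contains $xy$. Delete this edge and expand the segments.

For (b), call a pairing of the four segments valid if it does not pair the two ends of the third path. Exactly two of the three pairings are valid. Suppose a valid pairing has both pairs linked, and the first pair stays linked when the segments of the second are contracted. Contract all four segments, and add new edges of weight $w(F)$ between $x$ and $y$ and between the members of the second pair. Lemma~\ref{lem:close} gives a cycle through both new edges and loses at most $\eps w(F)$. Expand the first pair, delete the second new edge, and apply Lemma~\ref{lem:close} again as in (a). So it suffices to find such a pairing.

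Discard any fan path containing both $v$ and $v'$, and stop each path from $v$ when it first meets $J$. Split $J'$ into $N$ subpaths, each containing the ends of $N$ paths from $v'$. If one of these subpaths is missed by $N$ paths from $v$, shorten $F$ so that it ends with this subpath, and use the given pairing with this subpath in place of $J'$.

Otherwise at least $N$ paths from $v$ meet all $N$ subpaths. They show that $J$ and $J'$ are linked, and that $v$ and $J'$ are linked in $H-J$. Any set of fewer than $N$ vertices misses one of the subpaths, and apart from $v$ and $v'$ it misses a path from $v'$ to this subpath and one of these $N$ paths from $v$. By Menger's theorem, $v'$ is linked to $v$ and to $J$. Thus both $(J,J'),(v,v')$ and $(v,J'),(v',J)$ satisfy the linking conditions, and at least one of these pairings is valid.
\end{proof}

Now let $G$, $C$ and $B$ be as in Lemma~\ref{lem:key}. Identify the vertices of $B$ with $1,\dots,n$ in order. If $n=1$, there is a fan of size $k$ from $B$ to $C$ with no inner vertex on $C$. No two of its ends are adjacent on $C$, so $|C|\ge2k$. Assume therefore that $n\ge2$, and put $r=\lfloor n/k^3\rfloor$.

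If $n<k^3$, call every vertex of $B$ a \emph{source} and fix such a fan of size $k$ from it to $C$. If $n\ge k^3$, take a minimum set $S$ meeting all $B$--$C$ paths, together with $|S|\le2k^2$ disjoint $B$--$C$ paths. In this case the sources are the vertices of $B-S$. Take a fan from each source, cut its paths where they first meet $S$, and continue them along the disjoint paths. This again gives a fan, and all these fans end in one set of at most $2k^2$ vertices of $C$.

The paths of these fans are called \emph{routes}. The \emph{foot} of a route is its last vertex on $B$. A \emph{tail} is a path from $B$ to $C$ with no inner vertex on $B\cup C$. A route with source $v$ and foot $z$ is \emph{near} if $|z-v|\le r$. It is \emph{flanked} if it is not near and each of the intervals
\[ [\,z-\eps|z-v|,\ z)\qquad\text{and}\qquad(z,\ z+\eps|z-v|\,] \]
contains the feet of $N_1$ routes from $v$. Its \emph{flanks} $J^-$ and $J^+$ are then the shortest subpaths of $B$ immediately to the left and right of $z$ that contain $N_1$ such feet. Thus $v$ has a fan of size $N_1$ to each flank in $G-C$.

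Call near and flanked routes \emph{usable}. The vertices of $B$ at distance more than $r$ from $v$ split into $O(\log k)$ intervals, on each of which the distance from $v$ varies by a factor of at most $1+\eps$. In each interval, all but the first and last $N_1$ feet belong to flanked routes. So every source has at least $k-O(\log k)\ge(1-\eps)k$ usable routes.

Two flanked routes form a \emph{bad pair} if their sources are distinct and not linked in $G-C$, and a flank of one of them contains the foot of some route from the source of the other.

\begin{claim}\label{cl:bad}
If distinct sources $v,v'$ are not linked in $G-C$, then only $O(1)$ routes from $v$ have a flank containing the foot of a route from $v'$.
\end{claim}

\begin{proof}
Among $(2N_1+1)(3N+3)$ such routes, we could find $3N+3$ for which the intervals formed by the foot and both flanks are disjoint. Each gives a walk from $v$ to $v'$ along a route from $v$, this interval, and a route from $v'$. Every other vertex, and any edge $vv'$, lies in at most three of these walks. By Menger's theorem $v$ and $v'$ would be linked.
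\end{proof}

\begin{claim}\label{cl:pair}
Let $z_1<z_2$ be joined to $x,y\in V(C)$ by disjoint tails. For $i=1,2$, suppose that $u_i=z_i$, or that $u_i$ is the source of a flanked route with foot $z_i$. Put $d=|u_1-u_2|$. Then there is an $x$--$y$ path with no inner vertex on $C$ and at least $d/4$ edges in $B$. Unless we have two flanked routes forming a bad pair, there is one with at least $(1-4\eps)d$ edges in $B$.
\end{claim}

\begin{proof}
Assume $d>0$, and write $\{u_1,u_2\}=\{v,v'\}$ with $v<v'$. Let $J_i^\pm$ be the flanks at $z_i$, where defined. In each case we list disjoint subpaths of $B$, attach the two tails, and apply Lemma~\ref{lem:join} in $G-(V(C)\setminus\{x,y\})$. Edges of $[v,v']$ have weight one unless they lie inside an end segment used, and all other edges have weight zero. The total weight will always be at least $(1-2\eps)d$.

First suppose that $v\le z_1<z_2\le v'$ and $u_i\ne z_i$ for both $i$. If $J_1^+$ lies entirely to the left of $J_2^-$, apply (b) to $[v,z_1]$, $(z_1,z_2)$ and $[z_2,v']$, with the segments $J_1^+$ and $J_2^-$. Otherwise $z_2-z_1\le2\eps d$, and either $J_1^+$ contains the first vertex of $J_2^-$ or $J_2^-$ contains $z_1$. If $v$ and $v'$ are linked in $G-C$, apply (a) to $[v,z_1]$ and $[z_2,v']$. If not, the pair is bad, and we return to it below.

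In the remaining cases we may assume, reversing $B$ if necessary, that $z_1<v$ or $z_1=u_1=v$. If $z_2\ge v'-\eps d$, then $[z_1,z_2]$ and the tails already form the required path. So let $z_2<v'-\eps d$.

Suppose that $u_2=v'$. At least $N$ of the feet defining $J_2^-$ lie on the same side of $z_1$. Let $J$ be the part of $J_2^-$ on that side. Apply (a) to $[z_2,v']$ and the subpath from $z_1$ to the far end of $J$.

Suppose that $u_2=v$, so that $u_1=v'$ and $z_1<v$. Take the subpath formed by $z_1$ and $J_1^-$; recall that $v'$ has a fan to $J_1^-$. If $z_2=v$, add $[v,v']$ and apply (a). If $z_2<v$, add $[v,v']$ and the subpath formed by $z_2$ and $J_2^+$. If $z_2>v$, add $[v,z_2]$ and $(z_2,v']$. In the last two cases apply (b) with the segments $J_1^-$ and $J_2^+$.

In the case left open above, $z_2-z_1\le2\eps d$, so $|u_i-z_{3-i}|\ge(1/2-\eps)d$ for some $i$. Replacing $u_{3-i}$ by $z_{3-i}$ and using what we have proved gives at least $d/4$ edges.
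\end{proof}

Let $X\subseteq V(C)$ be the set of ends of usable routes. The subsets of $X$ that can be joined to $B$ by disjoint tails are the independent sets of a matroid without loops (a gammoid). So being \emph{parallel}, meaning equal or not joined to $B$ by two disjoint tails, is an equivalence relation on $X$. A \emph{run} is a maximal set of parallel vertices of $X$ that are consecutive in the cyclic order of $X$ on $C$.

By Menger's theorem, a single vertex meets all tails ending in a given run. Hence a source has at most one route into the run, unless it is this vertex. In particular there are at least two runs. For each run, \emph{retain} one usable route into it from every source that has one. For a run with $j$ vertices, at most $j-1$ usable routes are not retained.

The vertices of $X$ divide $C$ into paths, called \emph{gaps}. A gap is \emph{inner} if it joins consecutive vertices of a run, and \emph{outer} otherwise. As $C$ is a longest cycle, a gap is at least as long as any path between its ends with no inner vertex on $C$. In particular every gap has length at least two.

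For an outer gap, let $t$ be the number of retained routes into the two adjacent runs. Call the gap \emph{spoiled} if these routes include at least $\eps^2t^2/4$ bad pairs whose sources are at distance less than $2t$. Put $\iota=1$ if $n\le1/\eps$, and $\iota=0$ otherwise.

\begin{claim}\label{cl:gap}
An outer gap that is not spoiled has length at least $(1-8\eps)t/2+\iota-2r$.
\end{claim}

\begin{proof}
Let the gap have ends $x$ and $y$, and fix disjoint tails $Q_x,Q_y$ ending there. Let $a_x\in Q_x$ meet all tails into the run of $x$, and define $a_y$ likewise. The tail of each of our $t$ routes can be redirected to $x$ or $y$ by following $Q_x$ from $a_x$ or $Q_y$ from $a_y$. Among the vertices of $B$ that have a tail to $\{x,y\}$, call two \emph{equivalent} if they are equal or cannot be joined to $\{x,y\}$ by disjoint tails. As before, this is an equivalence relation. We classify routes by their feet.

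Suppose a source $v$ has two equivalent routes among the $t$. We show that their class is $\{v\}$. If $v$ is neither $a_x$ nor $a_y$, the two redirected tails meet at most in $v$, because $a_x$ separates the rest of $Q_x$ from $B$, and similarly for $a_y$. So both feet equal $v$, and by Menger's theorem $v$ is equivalent to no other vertex. If $v=a_x$, then $v$ is the foot of its route into the run of $x$, and every tail from another vertex of $B$ avoids $Q_x$. So again the class is $\{v\}$. The case $v=a_y$ is symmetric.

Order the $t$ routes by their sources and put $\tau=\lceil\eps t\rceil$. Let $\mathcal L$ and $\mathcal R$ consist of the first and last $\tau$ routes. Let $\alpha$ be the last source in $\mathcal L$ and $\omega$ the first source in $\mathcal R$. Each source occurs at most twice, so
\begin{equation}\label{eq:spread}
\omega-\alpha\ge t/2-\tau\ge t/2-1-\eps t.
\end{equation}
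Put $d_0=(1-4\eps)t/2-2+\iota$. If $d_0\le2r$, the claim holds because the gap has length at least two. So assume $d_0>2r$. We show that one of the following occurs.
\begin{enumerate}
\item[(A)] At least $\tau^2/4$ pairs of inequivalent routes have sources at distance at least $d_0$.
\item[(B)] The first vertex $z$ of $Q_x$ or $Q_y$ is inequivalent to the foot of a route whose source is at distance at least $d_0$ from $z$.
\end{enumerate}

If (A) fails, then by~\eqref{eq:spread} fewer than $\tau^2/4$ pairs in $\mathcal L\times\mathcal R$ are inequivalent. So one class $\mathcal P$ contains more than half of each of $\mathcal L$ and $\mathcal R$. At most one source has two routes in $\mathcal P$. If $\iota=1$, there is none: in that case every usable route has its source as its foot, so such a source would give $\omega\le\alpha$, contradicting~\eqref{eq:spread} and $d_0>0$. Thus at most $1-\iota$ sources have two routes in $\mathcal P$.

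Suppose that at most $2\tau-2$ routes lie outside $\mathcal P$. Then $t-4(\tau-1)\le\omega-\alpha+2-\iota$, so $\omega-\alpha\ge2d_0$. The first vertex of one of $Q_x,Q_y$ lies outside this class, and (B) follows.

Otherwise let $\alpha'\le\omega'$ be the sources of the $\tau$-th and the $\tau$-th last route outside $\mathcal P$. Counting routes by their sources gives
\[ t-4(\tau-1)\le(\omega-\alpha+1)+(\omega'-\alpha'+1)+1-\iota. \]
So $\omega'-\alpha\ge d_0$ or $\omega-\alpha'\ge d_0$. In the first case pair $\mathcal P\cap\mathcal L$ with the last $\tau$ routes outside $\mathcal P$. The second case is symmetric. Either way (A) holds.

Now apply Claim~\ref{cl:pair}, taking $u_i=z_i$ for near routes and for the vertex $z$ in (B). This changes the distance by at most $2r$. In case (B), or if some pair in (A) is not bad, the gap has length at least
\[ (1-4\eps)(d_0-2r)+2\ge(1-8\eps)t/2+\iota-2r, \]
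where the $2$ counts the edges at $x$ and $y$. If all pairs in (A) are bad, then one of them has sources at distance at least $2t$, as the gap is not spoiled. The gap then has length at least $t/2+2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We first bound the sum of $t$ over the spoiled gaps. A route is counted by at most two gaps. So by Claim~\ref{cl:bad}, each pair of sources contributes $O(1)$ bad pairs over all gaps together. There are at most $4sn$ pairs of sources at distance less than $4s$. Hence there are $O(n/s)$ spoiled gaps with $s\le t<2s$, and their values of $t$ sum to $O(n)$. There are $O(\log k)$ such ranges between $n/k^3$ and $2n$. Smaller values of $t$ occur only if $n\ge k^3$, when there are at most $2k^2$ gaps. Thus the sum is $O(n\log k)$. For the same reason, $r|X|=O(n)$.

If $\iota=1$, there are no flanked routes and hence no spoiled gaps. The sum of $t/2$ over all outer gaps is the number of retained routes. The number of other usable routes is at most the number of inner gaps, and each inner gap has length at least $1+\iota$. There are at least $(1-\eps)^2kn$ usable routes, and $|X|\ge(1-\eps)k$. Summing the lengths of the gaps and using Claim~\ref{cl:gap}, we get
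\[ |C|\ge(1-8\eps)(1-\eps)^2kn+\iota(1-\eps)k-O(n\log k). \]
If $\iota=0$, then $n\ge(1-\eps)(n+1)$. In both cases $|C|\ge(1-12\eps)k(n+1)$ for large $k$.
\end{proof}

\section{Further remarks}

Lemma~\ref{lem:key} is asymptotically sharp for every value of $|B|$. If $K_k$ is joined completely to $k+1$ disjoint copies of $K_n$, then a longest cycle has $k(n+1)$ vertices and avoids a path with $n$ vertices. The separator was used only to limit the number of length scales in Section~\ref{sec:key}, and it would be interesting to know whether the lemma holds without it.

Conjecture~\ref{conj} itself remains open, and the error term that our proof gives in Theorem~\ref{thm:cycles} decays extremely slowly. A proof of the exact bound will have to be sensitive to very small differences in length, as the following example shows. Form a tree from $2(k-1)$ disjoint paths on $2s+1$ vertices by joining a new vertex to their midpoints, and join this tree completely to $K_{k-1}$. The resulting graph is $k$-connected, and its longest cycles have length $(k-1)(2s+2)+2$. It has two cycles of length $(k-1)(2s+2)$ that share only $k-1$ vertices. A natural intermediate goal is a lower bound of the form $k-O(1)$.

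\end{document}
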